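\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Kol}{Kol}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bfseries Random Inscribed Polytopes\\ in Arbitrary Convex Bodies}
\author{Claude}
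\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We characterize the convex bodies in $\RR^d$ for which the weighted volume of the convex hull of $n$ random boundary points is asymptotically normal, and we find the order of its variance for every convex body. In $\RR^3$, for instance, the variance is always of order $n^{-3}$, and the central limit theorem holds precisely when the body has no vertex. For smooth bodies of positive curvature we obtain a Berry--Esseen bound of order $n^{-1/2}$, without logarithmic factors. The method also applies to points chosen inside the body. There it gives the central limit theorem and the order of the variance for all convex bodies in all dimensions $d\ge2$. The main tool is a Hardy-type inequality for caps, derived from Plancherel's theorem.

\smallskip\noindent
\textbf{Keywords.} Berry--Esseen bound, cap, central limit theorem, Hardy inequality, inscribed polytope, projective geometry, random polytope, variance.

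\smallskip\noindent
\textbf{MSC 2020.} Primary 52A22, 60D05; Secondary 42B10, 60F05.
\end{abstract}

\section{Introduction and main results}

\subsection{Background}

A random inscribed polytope is the convex hull of $n$ independent random points on the boundary of a convex body $K\subset\RR^d$. The fluctuations of its volume have been studied for bodies of class $C^2_+$. For these the variance has order $n^{-(d+3)/(d-1)}$, by results of Reitzner \cite{Rei03} and of Richardson, Vu and Wu \cite{RVW}. Th\"ale \cite{Tha18} proved asymptotic normality, and Turchi and Wespi \cite{TW} treated the other intrinsic volumes. Besau, Rosen and Th\"ale \cite{BRT} passed to weighted volumes, and thereby to projective geometries. Their main theorem bounds the Kolmogorov distance to the normal law by a multiple of
\begin{equation}\label{eq:old}
n^{-\frac12}(\log n)^{2\frac{d+1}{d-1}+1}.
\end{equation}
For face numbers, Reitzner and Sonnleitner \cite{RS} have since obtained the rate $n^{-1/2}$, again in the class $C^2_+$. For a simple polytope $K$ the asymptotics of the expected volume are known \cite{RSW}, but variance asymptotics and limit theorems are listed as open in \cite{RS}.

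For points chosen inside $K$, central limit theorems are available for bodies of class $C^2_+$ \cite{BT,LSY,Rei05,Vu}, for polytopes \cite{BRpoi}, and for all planar bodies \cite{Par1,Par2,Tha26}. The case of a general body in dimension $d\ge3$ is recorded as open in \cite{Tha26}.

In this article we remove all regularity assumptions on $K$ in both models. For inscribed polytopes the central limit theorem can then fail, and we determine exactly when it does.

\subsection{Inscribed polytopes in general convex bodies}

Let $d\geq2$ and let $K\subset\RR^d$ be a convex body, that is, a compact convex set with interior points. Let $\Phi$ be a measure on $K$ whose Lebesgue density lies between two positive constants. In the \emph{boundary model}, $\sigma$ is a probability measure on $\bd K$ whose density with respect to the Hausdorff measure $\mathcal H^{d-1}$ lies between two positive constants. Given independent points $X_1,X_2,\ldots$ with law $\sigma$, we write $K_\sigma(n)=[X_1,\ldots,X_n]$ for the convex hull of the first $n$, and put
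\[
F_n=\Phi(K_\sigma(n)),\qquad W_n=\frac{F_n-\EE F_n}{\sqrt{\Var F_n}}.
\]
We say that the central limit theorem holds if $W_n$ converges in distribution to a standard Gaussian variable $Z$. The Kolmogorov distance is $d_{\Kol}(W_n,Z)=\sup_t|\PP(W_n\le t)-\PP(Z\le t)|$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds with constants depending only on $K$, $\sigma$ and $\Phi$. Estimates involving $n$ are asserted for all sufficiently large $n$.

Write $|\cdot|$ for volume and $du$ for the uniform probability measure on $S^{d-1}$. For $p\in\RR^d$ let
\begin{equation}\label{eq:cap}
\ell_p(x)=\max_{y\in K}\langle p,y-x\rangle,\qquad C(p)=\{x\in K:\ell_p(x)\le1\}.
\end{equation}
For $u\in S^{d-1}$ and $h>0$, the set $C(u/h)$ is the cap of height $h$ in direction $u$. A \emph{vertex} of $K$ is a boundary point whose normal cone has interior points. The limit
\[
\tau_K(u)=\lim_{h\downarrow0}h^{-d}\,|C(u/h)|\in(0,\infty]
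\]
exists, and it is finite exactly when $u$ is interior to the normal cone at a vertex (see Section~\ref{sec:class}).

\begin{theorem}\label{thm:class}
Consider the boundary model for an arbitrary convex body $K\subset\RR^d$.
\begin{enumerate}
\item[(a)] If $d=3$, then $\Var F_n\asymp n^{-3}$, and the central limit theorem holds if and only if $K$ has no vertex.
\item[(b)] If $d\ge4$, then the central limit theorem holds if and only if
\[
I(K):=\int_{S^{d-1}}\tau_K(u)^{\frac{d-3}{d-1}}\,du=\infty .
\]
If $I(K)<\infty$, as is the case for every polytope, then $\Var F_n\asymp n^{-\frac{2d}{d-1}}$.
\item[(c)] If $d=2$, then the central limit theorem fails if $K$ has a vertex, and it holds if $\bd K$ is of class $C^{1,\alpha}$ with $\alpha>1/2$.
\end{enumerate}
\end{theorem}

The exact criterion in the plane is contained in Theorem~\ref{thm:main} below.

\begin{example}
For $d\ge3$ the central limit theorem holds whenever $\bd K$ is of class $C^1$, and also for half-balls and for cylinders over a ball. For $d\ge4$ it suffices that $\bd K$ contain an open piece of class $C^2_+$, however irregular the rest may be. For the cone over a ball it fails in $\RR^3$ and holds in all higher dimensions. For polytopes it always fails.
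\end{example}

\subsection{Smooth bodies and projective geometries}

For the bodies treated in \cite{BRT}, the logarithm in \eqref{eq:old} is not needed.

\begin{theorem}\label{thm:rate}
Consider the boundary model. Suppose that a ball rolls freely in $K$ and that $K$ slides freely in a ball, as happens when $K$ is of class $C^2_+$. Then
\[
d_{\Kol}(W_n,Z)\lesssim n^{-1/2}.
\]
\end{theorem}

\begin{remark}\label{rem:proj}
All our theorems remain true for a finite measure $\Phi$ whose density is bounded above and below only near $\bd K$. They also remain true if $K_\sigma(n)$ is replaced by its convex hull with a fixed convex body in $\inte K$; see Section~\ref{sec:proj}. Thus Theorem~\ref{thm:rate} sharpens the main theorem of \cite{BRT} in its full generality. Moreover, Theorem~\ref{thm:class} applies to the Riemannian, Finsler and dual volumes considered there, and in particular to arbitrary convex bodies in hyperbolic space, in an open hemisphere, or in the Hilbert geometries of \cite{BRT}.
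\end{remark}

\subsection{Random points inside a convex body}

In the \emph{interior model}, $\sigma$ is instead a probability measure on $K$ whose Lebesgue density lies between two positive constants. The remaining notation is unchanged. The \emph{wet part} $K(t)$ is the union of all caps of volume at most $t$.

\begin{theorem}\label{thm:interior}
In the interior model the central limit theorem holds for every convex body $K\subset\RR^d$, $d\ge2$. More precisely, with $\gamma>0$ depending only on $d$,
\[
\Var F_n\asymp\frac{|K(1/n)|}{n},\qquad
d_{\Kol}(W_n,Z)\lesssim\big(n\,|K(1/n)|\big)^{-\gamma}\lesssim(\log n)^{-(d-1)\gamma}.
\]
\end{theorem}

For uniform points and ordinary volume, the lower variance bound is due to B\'ar\'any and Reitzner \cite{BRvar}. The matching upper bound was known for bodies of class $C^2_+$ \cite{Rei03}, for polytopes \cite{BRvar} and in the plane \cite{Par1,Par2}.

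\subsection{A criterion for asymptotic normality}

The results above come from one theorem covering both models. Set $\theta=1$ in the boundary model and $\theta=0$ in the interior model. Define
\[
h_n(u)=\sup\{h>0:\sigma(C(u/h))\le1/n\},\qquad u\in S^{d-1},
\]
where $\sup\emptyset=0$. The value $0$ occurs only at the finitely many normals of facets of $\sigma$-measure at least $1/n$. Put
\[
v_n=\frac1{n^3}\int_{S^{d-1}}h_n(u)^{3\theta-d}\,du,\qquad
\eps_n=\frac{\sup_u h_n(u)^{2\theta}}{n^2\,v_n}.
\]

\begin{theorem}\label{thm:main}
For every convex body $K\subset\RR^d$, $d\geq2$, and in both models:
\begin{enumerate}
\item[(i)] $\Var F_n\asymp v_n$;
\item[(ii)] $d_{\Kol}(W_n,Z)\lesssim\eps_n^{\gamma}$, where $\gamma>0$ depends only on $d$;
\item[(iii)] the central limit theorem holds if and only if $\eps_n\to0$.
\end{enumerate}
\end{theorem}

The condition $\eps_n\to0$ is of Lindeberg--Feller type. It says that the largest volume of a cap of probability at most $1/n$ is negligible compared with the standard deviation. Our exponent $\gamma$ is small and we do not claim that it is optimal. Nor do we prove a lower bound matching Theorem~\ref{thm:rate}.

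In \cite{BRT} the difference operators are controlled by uniform estimates for visibility regions. These are not available in general, because a single point may lie in a great many essentially different small caps. We bound the overlap of caps in $L^r$ instead, for some $r>2$, and use a normal approximation bound that needs only moments of this order.

\section{Preliminaries}

We assume that $0\in\inte K$. The letter $c$ stands for positive constants that may change from line to line, and $c_d$ for those depending only on $d$. Standard facts on convex bodies can be found in \cite{Sch}.

\subsection{Geometric tools}

The functions $\ell_p$ in \eqref{eq:cap} are exactly the affine functions with minimum $0$ on $K$. Every closed half-space that meets $\inte K$ cuts off a cap $C(p)$, and $C(p)$ depends continuously on $p$. We integrate over caps using Lebesgue measure $dp$. In the coordinates $p=u/h$ it is a multiple of $h^{-d-1}\,dh\,du$. We abbreviate
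\[
V(p)=|C(p)|,\qquad m(p)=\sigma(C(p)),\qquad \delta(p)=\min\{1,1/\|p\|\}.
\]

Let $\Lambda\ge1$. The homothety of ratio $1/\Lambda$ centred at a zero of $\ell_p$ in $K$ maps $C(p/\Lambda)$ into $C(p)$. Since $\ell_q\ge0$ on $K$, it follows that
\begin{equation}\label{eq:dilate}
V(p/\Lambda)\le\Lambda^dV(p),\qquad C(p)\subset C(q)\ \Longrightarrow\ C(p/\Lambda)\subset C(q/\Lambda).
\end{equation}
Also, every convex body $C$ with centroid $x$ satisfies $C-x\subset-d(C-x)$. Therefore
\begin{equation}\label{eq:centroid}
\max_{C(p)}\ell_q\le(d+1)\,\ell_q(x)\qquad\text{if $x$ is the centroid of $C(p)$.}
\end{equation}

In the boundary model, $m(p)$ is comparable to the surface area of the convex body $C(p)$, because the base of a cap has no more area than the rest of its boundary. The ratio of volume to surface area of a convex body lies between $1/d$ times its inradius and its inradius. The inradius of $C(p)$ is comparable to $\delta(p)$, since $C(p)$ lies in a slab of width $1/\|p\|$ and contains a homothet of $K$ of ratio $c\,\delta(p)$. Hence, in both models,
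\begin{equation}\label{eq:mV}
V(p)\asymp\delta(p)^\theta m(p),\qquad m(p/\Lambda)\lesssim\Lambda^dm(p).
\end{equation}
We fix $\kappa\ge2$ such that $m(p/2)\le\kappa\,m(p)$ for all $p$.

For $x\in\inte K$ put
\[
P(x)=\{p:x\in C(p)\}=(K-x)^\circ,\qquad\psi(x)=|P(x)|,\qquad B(x)=(K-x)\cap(x-K).
\]
The set $x+B(x)$ is the Macbeath region of $x$. By John's theorem $|B(x)|\,|B(x)^\circ|\ge c_d$. As $B(x)^\circ\subset P(x)-P(x)$, the Rogers--Shephard inequality gives $|B(x)|\,\psi(x)\ge c_d$. A cap containing $x$ contains at least half the volume of $x+\frac12B(x)$, so
\begin{equation}\label{eq:mahler}
\big|C(p)\cap\big(x+\tfrac12B(x)\big)\big|\,\psi(x)\ge c_d\qquad\text{for }x\in C(p)\cap\inte K.
\end{equation}
In the other direction, $P(x)\subset(C(p)-x)^\circ$ and the Blaschke--Santal\'o inequality show that
\begin{equation}\label{eq:santalo}
V(p)\,\psi(x)\le c_d\qquad\text{if $x$ is the centroid of $C(p)$.}
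\end{equation}

The next lemma is a continuous substitute for the economic cap covering of B\'ar\'any and Larman \cite{BL}. Set $\lambda=3(d+2)$ and
\[
\cN(p)=\{q\in\RR^d:C(q)\subset C(p)\subset C(q/\lambda)\}.
\]
By \eqref{eq:dilate} and \eqref{eq:mV}, each of $V$, $m$ and $\delta^\theta$ is comparable on $\cN(p)$ to its value at $p$.

\begin{lemma}\label{lem:cover}
For all $p$ we have $\int_{\cN(p)}V(q)\,dq\ge c_d$.
\end{lemma}

\begin{proof}
Let $x$ be the centroid of $C(3p)$, and let $q=3p+p'$ with $p'\in P(x)$. Then $\ell_q=\ell_{3p}+\ell_{p'}-s$, where $s=\min_K(\ell_{3p}+\ell_{p'})$. Evaluating at $x$ shows that $0\le s\le2$. On $C(q)$ we thus have $\ell_{3p}\le3$, that is, $C(q)\subset C(p)$. On $C(3p)$ we have $\ell_q\le d+2$ by \eqref{eq:centroid}, so $C(p)\subset C(q/\lambda)$ by \eqref{eq:dilate}. Consequently $|\cN(p)|\ge\psi(x)\ge c_d/V(p)$ by \eqref{eq:mahler}. Finally, $V\ge\lambda^{-d}V(p)$ on $\cN(p)$.
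\end{proof}

Lowering a cap may leave its surface area almost unchanged. By tilting it as well, one can shrink it in all directions.

\begin{lemma}\label{lem:shrink}
Let $0<\eta<1$ and $\Lambda=6d^2/\eta^2$. For every $p$ there is $q$ with $m(q)\lesssim\eta\,m(p)$ and $C(p)\subset C(q/\Lambda)$.
\end{lemma}

\begin{proof}
By John's theorem there are affine coordinates in which $B^d\subset C(p)\subset dB^d$, where $B^d$ is the unit ball. We work in these coordinates. As $0\le\ell_p\le1$ on $B^d$, the gradient of $\ell_p$ has norm at most $1/2$. Let $y_0$ minimize $\ell_p(y)-\|y\|^2/(2d^2)$ over $C(p)$. Comparison with a zero of $\ell_p$ gives $\ell_p(y_0)\le1/2$, and hence $K\cap(y_0+B^d)\subset C(p)$. By minimality,
\[
\ell(y):=\ell_p(y)-\ell_p(y_0)-\frac{\langle y_0,y-y_0\rangle}{d^2}\ge\frac{\|y-y_0\|^2}{2d^2}\qquad\text{for }y\in C(p).
\]
So the affine function $\ell$ has a local, hence global, minimum $0$ on $K$ at $y_0$, and $2d^2\eta^{-2}\ell=\ell_q$ for some $q$. The last display gives $C(q)\cap(y_0+B^d)\subset y_0+\eta B^d$. By convexity $C(q)\subset y_0+\eta B^d$. Thus $C(q)$ lies in a translate of $\eta\,C(p)$, a statement that does not depend on the coordinates. Volume and surface area are monotone on convex bodies, so $m(q)\lesssim\eta\,m(p)$. Finally, $\ell\le3$ on $C(p)$.
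\end{proof}

\subsection{A Hardy inequality for caps}

The contour argument in the following proof is the classical one for the Fej\'er--Riesz inequality; see \cite{Dur}. Cap volumes are also linked to Fourier analysis in the study of the average decay of $\widehat{\id_K}$; see \cite{BHI}.

\begin{lemma}\label{lem:hardy}
For every $g\in L^2(K)$,
\[
\int_{\RR^d}\Big|\int_{C(p)}g(x)\,dx\Big|^2dp\le e^2(2\pi)^d\int_K|g(x)|^2\,dx.
\]
In particular, for every Borel set $E\subset K$,
\begin{equation}\label{eq:carleson}
\int_{\RR^d}\id\{C(p)\subset E\}\,V(p)^2\,dp\le e^2(2\pi)^d\,|E|.
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may take $g\ge0$ smooth and compactly supported in $\inte K$. For $u\in S^{d-1}$ consider the entire function $G_u(\zeta)=\int g(x)e^{-\zeta\ell_u(x)}\,dx$. Since $\ell_u\ge0$ on $K$, integration by parts in direction $u$ gives $G_u(\zeta)=O(|\zeta|^{-k})$ on $\{\operatorname{Re}\zeta\ge0\}$ for every $k$. Cauchy's theorem for $G_u(\zeta)^2\zeta^{d-1}$ in the first quadrant therefore yields
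\[
\int_0^\infty G_u(s)^2s^{d-1}\,ds\le\int_0^\infty|G_u(is)|^2s^{d-1}\,ds .
\]
Here $G_u(s)\ge e^{-1}\int_{C(su)}g$, while $|G_u(is)|=|\hat g(su)|$ with $\hat g(p)=\int g(x)e^{-i\langle p,x\rangle}dx$. Integrate over $u$ and apply Plancherel's theorem. For \eqref{eq:carleson}, take $g=\id_E$.
\end{proof}

For measurable $f\ge0$ on $\RR^d$ define
\[
Tf(z)=\int_{\RR^d}f(p)\,V(p)\,\id_{C(p)}(z)\,dp,\qquad z\in K.
\]
By duality, Lemma~\ref{lem:hardy} is an $L^2$ bound for $T$. We go beyond the exponent $2$ by summing a Neumann series, a device borrowed from Rubio de Francia \cite{RdF}.

\begin{lemma}\label{lem:Lr}
There is $r_d\in(2,3]$, depending only on $d$, such that
\[
\int_K(Tf)^r\,dz\le c_d\int_{\RR^d}f^r\,V^2\,dp\qquad\text{for }1\le r\le r_d.
\]
\end{lemma}

\begin{proof}
Let $Qg(p)=\int_{C(p)}g$. The operator $R=Q^*Q$ on $L^2(K)$ has kernel $|P(y)\cap P(y')|$, and its norm is at most $\omega=e^2(2\pi)^d$. We first bound its powers from below.

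Fix $p$ and $z\in C(p)\cap\inte K$, and let $x$ be the centroid of $C(p)$. Let $J\ge0$ be the least integer with $4^{d(J+1)}>\psi(z)/\psi(x)$. By \eqref{eq:santalo},
\begin{equation}\label{eq:J}
4^{dJ}\ge c_dV(p)\psi(z).
\end{equation}
Since $\psi$ is continuous, there are points $z=x_0,x_1,\ldots,x_J$, in this order on the segment from $z$ to $x$, with $\psi(x_j)=4^{-dj}\psi(z)$. For all $q$ and $i<j$ we have
\[
\ell_q(x_i)\le(d+1)\,\ell_q(x_j).
\]
Indeed, either $\ell_q$ is non-decreasing along the segment, or \eqref{eq:centroid} gives $\ell_q(x_i)\le(d+1)\ell_q(x)\le(d+1)\ell_q(x_j)$.

Put $U_j=C(p)\cap(x_j+\frac12B(x_j))$. On $U_j$ we have $\frac12\ell_q(x_j)\le\ell_q\le\frac32\ell_q(x_j)$ for all $q$. Thus $(2/3)^d\le\psi/\psi(x_j)\le2^d$ on $U_j$, and the sets $U_j$ are pairwise disjoint. Moreover, if $i<j$, $y\in U_i$ and $y'\in U_j$, then $P(y)\cap P(y')\supset(2d+2)^{-1}P(x_j)$. By \eqref{eq:mahler} there is $\alpha=\alpha(d)>0$ with
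\[
\int_{U_j}|P(y)\cap P(y')|\,dy'\ge\alpha\qquad\text{for }y\in U_i,\ i<j.
\]
Restrict the $N$-fold integral $R^N\id_{C(p)}(z)$ to the disjoint sets $U_{j_1}\times\dots\times U_{j_N}$ with $1\le j_1<\dots<j_N\le J$. This gives $R^N\id_{C(p)}(z)\ge\binom JN\alpha^N$. Hence, by \eqref{eq:J},
\[
\sum_{N\ge0}(2\omega)^{-N}R^N\id_{C(p)}(z)\ge\Big(1+\frac{\alpha}{2\omega}\Big)^J\ge c_d\big(V(p)\psi(z)\big)^\beta
\]
for some $\beta=\beta(d)\in(0,1]$. The left side, as a function of $(z,p)\in K\times\RR^d$, is the non-negative kernel of the bounded operator $\sum_N(2\omega)^{-N}R^NQ^*$. So the kernel $\id_{C(p)}(z)(V(p)\psi(z))^\beta$ defines an operator $L^2(\RR^d)\to L^2(K)$ of norm at most $c_d$.

Write $T=\sum_{j\ge0}T_j$, where the kernel of $T_0$ is restricted to $V(p)\psi(z)<2$, and that of $T_j$, $j\ge1$, to $2^j\le V(p)\psi(z)<2^{j+1}$. We have shown that $T_j:L^2(V^2dp)\to L^2(K)$ has norm at most $c_d2^{-\beta j}$. On $L^\infty$ its norm is at most $2^{j+1}$, because $|P(z)|=\psi(z)$. By the Riesz--Thorin theorem, its norm on $L^r$ for $r\ge2$ is at most $c_d2^{j(r-2-2\beta)/r}$. This is summable for $r=r_d:=2+\beta$. The case $r=1$ is Fubini's theorem, and interpolation gives the remaining exponents.
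\end{proof}

We shall use the following version, in which the integral is taken with respect to $\sigma$.

\begin{lemma}\label{lem:trace}
Fix $r\in[2,r_d)$. If $0\le f\le1$, then
\[
\int\big(T(\delta^\theta f)\big)^r\,d\sigma\lesssim\int_{\RR^d}\delta^{(r-1)\theta}f\,V^2\,dp.
\]
\end{lemma}

\begin{proof}
For $\theta=0$ this follows from Lemma~\ref{lem:Lr}. Let $\theta=1$, $\Lambda=1+\diam K$, and $f_j=f\,\id\{2^{-j-1}<\delta\le2^{-j}\}$ for $j\ge0$. If $f_j(p)>0$, $z\in C(p)$ and $1-2^{-j-1}\le s\le1$, then $\ell_p(sz)=s\ell_p(z)+(1-s)\ell_p(0)\le\Lambda$. For such $s$ it follows that
\[
Tf_j(z)\le\Lambda^d\,T[f_j(\Lambda\,\cdot\,)](sz).
\]
The Jacobian of $(s,z)\mapsto sz$ is bounded below on $[\frac12,1]\times\bd K$. Averaging over $s$ and using Lemma~\ref{lem:Lr} and \eqref{eq:dilate}, we find that
\begin{equation}\label{eq:level}
\int\big(Tf_j+(Tf_j)^{r_d}\big)\,d\sigma\lesssim2^j\int f_j\,V^2\,dp.
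\end{equation}
For arbitrary numbers $t_j\ge0$ one has
\[
\Big(\sum_j2^{-j}t_j\Big)^r\lesssim\sum_j2^{-jr}\big(t_j+t_j^{r_d}\big).
\]
To see this, denote the sum on the right by $t^r$. Then $2^{-j}t_j\le t\min\{(2^jt)^{r-1},(2^jt)^{r/r_d-1}\}$, and the sum of these bounds is $O(t)$ because $1<r<r_d$. Now take $t_j=Tf_j(z)$, integrate, and apply \eqref{eq:level}.
\end{proof}

\subsection{Normal approximation bounds}

Let $f$ be a bounded, symmetric, measurable function of at most $n$ points of $K$. Put $D_zf(x)=f(z,x)-f(x)$ and $D_{z,z'}f=D_zD_{z'}f$. Let $F=f(X_1,\ldots,X_n)$, and let $W$ be its standardization when $\Var F>0$. We write $\|\cdot\|_s$ for the norm in $L^s(\PP)$.

Our first bound is a second-order Poincar\'e inequality in the spirit of Chatterjee \cite{Cha}. On the Poisson space, bounds requiring only moments of order $r>2$ were found by Trauthwein \cite{Tra}.

\begin{lemma}\label{lem:normal}
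Let $a,b\ge0$ be measurable, with $b$ symmetric, and suppose that for all $z,z'$
\[
\|D_zf(z',X_3,\ldots,X_n)\|_4\le a(z),\quad
\|D_{z,z'}f(X_3,\ldots,X_n)\|_4\le b(z,z'),\quad
n\!\int\! b(z,\cdot)\,d\sigma\le a(z).
\]
Then $\Var F\le n\int a^2\,d\sigma$. For $2<r\le4$ there is $c_r$, depending only on $r$, such that
\[
d_{\Kol}(W,Z)\le c_r\Big(\frac{n\int a^r\,d\sigma}{(\Var F)^{r/2}}\Big)^{\frac1{r+1}}.
\]
\end{lemma}

\begin{proof}
The variance bound is the Efron--Stein inequality. Put
\[
g_i(z)=\EE[F\mid X_1,\ldots,X_{i-1},X_i=z]-\EE[F\mid X_1,\ldots,X_{i-1}],\qquad U=\sum_{i=1}^n\int g_i^2\,d\sigma .
\]
The $g_i(X_i)$ are martingale differences with sum $F-\EE F$, and $U$ is the sum of their conditional variances. With $s=r/2$, the theorem of Heyde and Brown \cite{HB} states that
\[
d_{\Kol}(W,Z)^{r+1}\le c_r(\Var F)^{-s}\Big(\sum_i\EE|g_i(X_i)|^r+\EE|U-\EE U|^s\Big).
\]
Let $\bar a=\int a\,d\sigma$. Jensen's inequality gives $\|g_i(z)\|_4\le a(z)+\bar a$, and this holds also conditionally on any single $X_j$. Hence the first sum is at most $2^rn\int a^r\,d\sigma$.

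Let a superscript $j$ indicate that $X_j$ has been replaced by an independent copy $X_j'$. The inequality of von Bahr and Esseen \cite{vBE} says that $\EE|\sum\xi_j|^s\le2\sum\EE|\xi_j|^s$ for martingale differences $\xi_j$ and $1\le s\le2$. With Jensen's inequality it yields
\[
\EE|U-\EE U|^s\le2\sum_j\EE|U-U^j|^s .
\]
Condition on $(X_j,X_j')=(y,y')$. For $i\le j$ we have $g_i=g_i^j$. For $i>j$, the difference $g_i(z)-g_i^j(z)$ is the $\sigma$-average over $z'$ of a conditional expectation of
\[
(D_{z,y}-D_{z,y'}-D_{z',y}+D_{z',y'})f,
\]
evaluated at the other $n-2$ points. Its conditional $L^4$-norm is therefore at most $b(z,y)+b(z,y')+(a(y)+a(y'))/n$. We factor $g_i^2-(g_i^j)^2$ and use H\"older's inequality. The conditional $L^2$-norm of $U-U^j$ is then at most
\[
2H(y)+2H(y')+6\bar a\,(a(y)+a(y')),\qquad\text{where } H(y)=n\int a(z)b(z,y)\,\sigma(dz).
\]
By H\"older's inequality again, $H(y)^s\le a(y)^{s-1}\,n\int a(z)^sb(z,y)\,\sigma(dz)$. Since $a(y)^{s-1}a(z)^s\le a(y)^{r-1}+a(z)^{r-1}$ and $b$ is symmetric, we get $\int H^s\,d\sigma\le2\int a^r\,d\sigma$. Thus $\EE|U-U^j|^s\le c_r\int a^r\,d\sigma$, which finishes the proof.
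\end{proof}

The second bound is needed only for Theorem~\ref{thm:rate}. It is \cite[Lemma~2.3]{BRT} and goes back to \cite{Cha,LP}. For an $n$-tuple $Y$, let $D_if(Y)$ and $D_{i,j}f(Y)$ denote $D_{Y_i}f$ and $D_{Y_i,Y_j}f$, evaluated at the remaining entries. Take three independent copies of $X=(X_1,\ldots,X_n)$. A \emph{recombination} is a vector whose $i$-th entry is, for each $i$, the $i$-th entry of one of these copies. With suprema over recombinations, let
\begin{align*}
B_1&=\sup\EE\big[\id\{D_{1,2}f(Y)\ne0\}\,\id\{D_{1,3}f(Y')\ne0\}\,D_2f(Y'')^2\,D_3f(Y''')^2\big],\\
B_2&=\sup\EE\big[\id\{D_{1,2}f(Y)\ne0\}\,D_1f(Y')^2\,D_2f(Y'')^2\big],\qquad B_3=\EE\,D_1f(X)^4 .
\end{align*}

\begin{lemma}\label{lem:stein}
With an absolute constant $c$,
\[
d_{\Kol}(W,Z)\le\frac{c\sqrt n}{\Var F}\Big(n\sqrt{B_1}+\sqrt{nB_2}+\sqrt{B_3}\Big).
\]
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}

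We first express $v_n$ and $\eps_n$ through integrals over caps. We then estimate the difference operators, bound the variance from below, and combine the results.

\subsection{The scale of the fluctuations}

For $t>0$ define
\[
S(t)=\int_{\{m\le t\}}V(p)^3\,dp,\qquad M(t)=\sup\{V(p):m(p)\le t\},
\]
and write $S_n=S(1/n)$, $M_n=M(1/n)$. These quantities are positive by Lemmas~\ref{lem:cover} and~\ref{lem:shrink}. By \eqref{eq:carleson} the function $V^2$ is integrable. Since $0<V\lesssim m$, dominated convergence gives $S(t)=o(t)$ as $t\to0$, that is,
\begin{equation}\label{eq:rho}
\rho_n:=\sqrt{nS_n}\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\cE,\cE'\subset\RR^d$ be Borel sets and $\Lambda\ge1$. Suppose that for each $p\in\cE$ there is $p'$ with $C(p)\subset C(p'/\Lambda)$ and $\cN(p')\subset\cE'$. Then $\int_{\cE}V^3\,dp\lesssim\Lambda^{2d}\int_{\cE'}V^3\,dp$.
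\end{lemma}

\begin{proof}
For $q\in\cN(p')$ we have $C(p)\subset C(q/(\lambda\Lambda))$ by \eqref{eq:dilate}. Lemma~\ref{lem:cover}, Fubini's theorem and \eqref{eq:carleson} give
\[
\int_\cE V^3\,dp\lesssim\int_{\cE'}V(q)\int\id\big\{C(p)\subset C\big(\tfrac q{\lambda\Lambda}\big)\big\}V(p)^3\,dp\,dq
\lesssim\int_{\cE'}V(q)\,V\big(\tfrac q{\lambda\Lambda}\big)^2\,dq .
\]
Now apply \eqref{eq:dilate}.
\end{proof}

\begin{lemma}\label{lem:scale}
We have $S(2t)\lesssim S(t)$ and $M(2t)\lesssim M(t)$ for all $t>0$, and $t\,\delta(p)^\theta\lesssim M(t)$ whenever $m(p)\le t\le1$. Moreover,
\[
v_n\asymp S_n,\qquad\eps_n\asymp M_n^2/S_n .
\]
\end{lemma}

\begin{proof}
The case $t\ge1$ is trivial, so let $t<1$. Suppose that $m(p)\le2t$, and let $k\ge0$ be minimal with $m(2^{-k}p)>t$. Then $m(2^{-k}p)\le\kappa t$. Lemma~\ref{lem:shrink}, with a small constant $\eta$, provides a constant $\Lambda$ and a vector $p'$ with $m(p')\le t$ and $C(p)\subset C(2^{-k}p)\subset C(p'/\Lambda)$. Hence $M(2t)\le\Lambda^dM(t)$. Furthermore, $\cN(p')$ is contained in
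\[
\cE_t=\{q:m(q)\le t<m(q/(\lambda\Lambda))\},
\]
so Lemma~\ref{lem:transfer} yields
\begin{equation}\label{eq:Et}
S(t)\le S(2t)\lesssim\int_{\cE_t}V^3\,dq\le S(t).
\end{equation}
If $m(p)\le t$, let $k$ be maximal with $m(2^{-k}p)\le t$. Then $m(2^{-k}p)>t/\kappa$, and \eqref{eq:mV} gives $M(t)\ge V(2^{-k}p)\gtrsim t\,\delta(p)^\theta$.

Now take $t=1/n$ and a direction $u$ with $h_n(u)>0$. Clearly $h_n(u)\le\diam K$. By the definition of $h_n$ and by \eqref{eq:mV}, we have $m(u/h_n(u))\asymp1/n$ and
\begin{equation}\label{eq:Vh}
V(u/h_n(u))\asymp h_n(u)^\theta/n .
\end{equation}
Up to endpoints, $u/h\in\cE_{1/n}$ means that $h_n(u)/(\lambda\Lambda)<h<h_n(u)$. Evaluating the integral in \eqref{eq:Et} in the coordinates $(u,h)$ gives $S_n\asymp v_n$. Finally, \eqref{eq:Vh} shows that $M_n\asymp n^{-1}\sup_uh_n(u)^\theta$.
\end{proof}

\subsection{Bounds for the difference operators}

For a non-empty polytope $L\subset K$ and $z,z'\in K$ write
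\[
D_z\Phi(L)=\Phi([L,z])-\Phi(L),\qquad D_{z,z'}\Phi(L)=D_z\Phi([L,z'])-D_z\Phi(L).
\]
Note that $D_{z,z}\Phi(L)=-D_z\Phi(L)$. For $k=1,2$ let
\[
\chi_k(z,z';L)=\int_{\RR^d}\id\{z,z'\in C(p)\}\,\id\{C(\lambda p)\cap L=\emptyset\}\,V(p)^k\,dp .
\]
These quantities decrease when $L$ grows.

\begin{lemma}\label{lem:diff}
We have $|D_{z,z'}\Phi(L)|\lesssim\chi_2(z,z';L)$ and $\id\{D_{z,z'}\Phi(L)\ne0\}\lesssim\chi_1(z,z';L)$.
\end{lemma}

\begin{proof}
Let $y$ be a point at which $\id_{[L,z,z']}-\id_{[L,z]}-\id_{[L,z']}+\id_L$ does not vanish. Then $y\in[L,z,z']\setminus L$, and $y$ belongs either to both of $[L,z]$ and $[L,z']$ or to neither. We claim that some closed half-space disjoint from $L$ contains $y$, $z$ and $z'$.

Consider the closed half-spaces that miss $L$ and have $y$ on their boundary. Their normal vectors form a non-empty convex cone. If $y$ belongs to both sets, each of these half-spaces contains $z$ and $z'$. If $y$ belongs to neither, each of them contains $z$ or $z'$, at least one misses $z$, and at least one misses $z'$. The conditions of containing $z$ and of containing $z'$ then define two non-empty relatively closed sets that cover the cone. By connectedness they intersect, and the claim follows.

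Enlarging the half-space slightly, we obtain a cap $C(p_0)$ that contains $y,z,z'$ and misses $L$. Lemma~\ref{lem:cover} for $p_0$, with the substitution $q=\lambda p$, gives
\[
1\lesssim\int\id\{y,z,z'\in C(p)\}\,\id\{C(\lambda p)\cap L=\emptyset\}\,V(p)\,dp .
\]
This implies the second assertion, and integration over $y$ gives the first.
\end{proof}

The cap $C(\lambda p)$ misses $K_\sigma(n-3)$ with probability $(1-m(\lambda p))^{n-3}$. By \eqref{eq:mV} and Minkowski's inequality, there is a constant $c_0>0$ such that
\begin{equation}\label{eq:bk}
\|\chi_k(z,z';K_\sigma(n-3))\|_8\le b_k(z,z'):=\int\id\{z,z'\in C(p)\}\,V(p)^ke^{-3c_0nm(p)}\,dp .
\end{equation}
Integrating $b_2(z,\cdot)$ against $n\sigma$ produces a factor $nm(p)\le c_0^{-1}e^{c_0nm(p)}$. So the hypotheses of Lemma~\ref{lem:normal} hold for $F=F_n$, with $b$ a constant multiple of $b_2$ and
\[
a(z)=c_1\int\id\{z\in C(p)\}\,V(p)^2e^{-2c_0nm(p)}\,dp ,
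\]
where $c_1$ is a sufficiently large constant.

\begin{lemma}\label{lem:moments}
For fixed $r\in[2,r_d)$ we have $n\int a^r\,d\sigma\lesssim M_n^{r-2}S_n$.
\end{lemma}

\begin{proof}
Let $f=c_0nm\,e^{-2c_0nm}\le1$. By \eqref{eq:mV} we have $a\asymp n^{-1}T(\delta^\theta f)$, and Lemma~\ref{lem:trace} gives
\[
n\int a^r\,d\sigma\lesssim n^{1-r}\int\delta^{(r-1)\theta}f\,V^2\,dp\asymp\int\big(\delta^\theta/n\big)^{r-2}\,V^3e^{-2c_0nm}\,dp .
\]
By Lemma~\ref{lem:scale} there is a constant $k$ such that, for all $j\ge0$, we have $S(2^j/n)\lesssim2^{jk}S_n$, and $\delta^\theta/n\lesssim M(2^j/n)\lesssim2^{jk}M_n$ on $\{nm\le2^j\}$. Split the integral into the regions $\{nm\le1\}$ and $\{2^{j-1}<nm\le2^j\}$, $j\ge1$. The exponential factor makes the resulting series converge.
\end{proof}

The case $r=2$, together with the monotonicity of $\chi_2$ in $L$, shows that
\begin{equation}\label{eq:upper}
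\Var F_n\lesssim S_n,\qquad\|F_{k+1}-F_k\|_2\lesssim\rho_n/n\quad\text{for all }k\ge n .
\end{equation}

\subsection{A lower bound for the variance}

The lower bound comes from the effect of an empty cap on the mean of $F_n$. Let $E_p$ be the event that $C(p)$ contains none of $X_1,\ldots,X_n$. If $m(p)\le1/2$, then
\begin{equation}\label{eq:empty}
\PP(E_p)=(1-m(p))^n\ge e^{-2nm(p)}.
\end{equation}
We use the following theorem of Hayakawa, Lyons and Oberhauser \cite{HLO}, valid for every probability measure $\sigma$ on $\RR^d$: if each closed half-space containing a point $y$ has measure at least $3d/n$, then $\PP(y\in K_\sigma(n))\ge1/2$.

\begin{lemma}\label{lem:hole}
There is a constant $A_0\ge1$ such that $\EE F_n-\EE[F_n\mid E_p]\gtrsim V(p)$ whenever
\begin{equation}\label{eq:adm}
A_0/n\le m(p)\le1/2\qquad\text{and}\qquad\delta(p)^\theta\ge A_0\rho_n .
\end{equation}
\end{lemma}

\begin{proof}
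Let $N$ be the index of the $n$-th term of $X_1,X_2,\ldots$ that falls outside $C(p)$, and let $L$ be the convex hull of these $n$ terms. Then $L$ has the law of $K_\sigma(n)$ given $E_p$. Since $K\setminus C(p)$ is convex, $L\subset K_\sigma(N)\setminus C(p)$. Therefore
\begin{equation}\label{eq:coupling}
\EE F_n-\EE[F_n\mid E_p]\ge\EE\,\Phi\big(K_\sigma(n)\cap C(p)\big)-\EE(F_N-F_n).
\end{equation}

Let $x$ be the centroid of $C(p)$ and let $y\in\frac12(x+C(p))$. If a cap $C(q)$ contains $y$, then $\ell_q(x)\le2$. Hence $C(p)\subset C(q/(2d+2))$ by \eqref{eq:centroid}, and $m(q)\gtrsim m(p)$ by \eqref{eq:mV}. For large $A_0$ the theorem quoted above applies to $y$. Integrating over $y$ shows that the first term on the right of \eqref{eq:coupling} is at least $cV(p)$.

The variable $N-n$ is a sum of $n$ independent geometric variables, so
\[
\EE\,(3/2)^{N-n}=\Big(\frac{1-m(p)}{1-\frac32m(p)}\Big)^n\le e^{2nm(p)}.
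\]
By the Cauchy--Schwarz inequality, Markov's inequality and \eqref{eq:upper},
\begin{align*}
\EE(F_N-F_n)&=\sum_{k\ge n}\EE\big[\id\{N>k\}(F_{k+1}-F_k)\big]\\
&\lesssim\frac{\rho_n}n\sum_{j\ge0}\min\big\{1,e^{2nm(p)}(2/3)^j\big\}^{1/2}\lesssim\rho_n\,m(p).
\end{align*}
By \eqref{eq:mV} and \eqref{eq:adm} this is at most a constant times $V(p)/A_0$. It remains to choose $A_0$ large.
\end{proof}

\begin{theorem}\label{thm:lower}
We have $\Var F_n\gtrsim S_n$.
\end{theorem}

\begin{proof}
Let $\cE=\{p:m(p)\le1/n,\ \delta(p)^\theta\ge\eta\rho_n\}$ with $0<\eta<1$. If $\theta=0$, the second condition is void for large $n$ by \eqref{eq:rho}. If $\theta=1$, the caps it excludes lie within distance $\eta\rho_n$ of $\bd K$ and satisfy $V\lesssim\eta\rho_n/n$. By \eqref{eq:carleson} they contribute at most $c\eta^2\rho_n^2/n=c\eta^2S_n$ to $S_n$. So we can fix $\eta$ such that $\int_\cE V^3\,dp\ge S_n/2$.

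Let $A\ge1$ be a constant. For $p$ with $m(p)\le1/n$, put $p'=2^{-k}p$, where $k$ is minimal with $nm(p')>A$. Then
\begin{equation}\label{eq:enlarge}
A<nm(p')\le\kappa A,\qquad\kappa^k>A .
\end{equation}
For $p\in\cE$ and $q\in\cN(p')$ we obtain, with constants independent of $A$,
\[
A\lesssim nm(q)\le\kappa A,\qquad\delta(q)^\theta\asymp\delta(p')^\theta\ge\min\{1,2^k\eta\rho_n\}.
\]
Let $\cE'$ be the set of all $q$ that satisfy \eqref{eq:adm} and $nm(q)\le\kappa A$. By \eqref{eq:rho} and \eqref{eq:enlarge} we can fix $A$ so large that $\cN(p')\subset\cE'$ for all large $n$ and all $p\in\cE$. Lemma~\ref{lem:transfer} then gives $\int_{\cE'}V^3\,dq\gtrsim S_n$.

We test $F_n$ against the random variable $G=\int_{\cE'}V(q)^2\,\id_{E_q}\,dq$. By Lemma~\ref{lem:hole} and \eqref{eq:empty},
\[
-\Cov(F_n,G)=\int_{\cE'}V(q)^2\,\PP(E_q)\big(\EE F_n-\EE[F_n\mid E_q]\big)\,dq\gtrsim S_n .
\]
Removing $X_i$ changes $G$ by at most $\int_{\cE'}V(q)^2\id_{C(q)}(X_i)\,dq\lesssim a(X_i)$. The Efron--Stein inequality and Lemma~\ref{lem:moments} give $\Var G\lesssim S_n$. Hence $\Var F_n\ge\Cov(F_n,G)^2/\Var G\gtrsim S_n$.
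\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from \eqref{eq:upper}, Theorem~\ref{thm:lower} and Lemma~\ref{lem:scale}. For (ii), take $r=(2+r_d)/2$. Lemmas~\ref{lem:normal}, \ref{lem:moments} and~\ref{lem:scale} give
\[
d_{\Kol}(W_n,Z)\lesssim\big(M_n^{r-2}S_n^{1-r/2}\big)^{\frac1{r+1}}\asymp\eps_n^\gamma,\qquad\gamma=\frac{r-2}{2(r+1)}.
\]
This also proves the sufficiency in (iii).

For the necessity, suppose that $W_n$ converges in distribution to $Z$, but $M_n\ge\eta\sqrt{S_n}$ along a subsequence for some $\eta>0$. We show that empty caps then make the lower tail of $W_n$ too heavy. For $n$ in the subsequence choose $p$ with $m(p)\le1/n$ and $V(p)\ge M_n/2$. Fix $A\ge A_0$ and take $p'$ as in \eqref{eq:enlarge}. By \eqref{eq:mV},
\[
\delta(p')^\theta\ge\delta(p)^\theta\gtrsim nM_n\ge\eta\sqrt n\,\rho_n,\qquad V(p')\gtrsim AM_n\ge A\eta\sqrt{S_n}.
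\]
In particular, $p'$ satisfies \eqref{eq:adm} for large $n$. Lemma~\ref{lem:hole} and \eqref{eq:upper} yield $\EE[-W_n\mid E_{p'}]\ge c\eta A$, with $c$ independent of $A$ and $n$. On the other hand, \eqref{eq:empty} gives
\[
\EE[-W_n\mid E_{p'}]\le t+e^{2\kappa A}\,\EE(-W_n-t)_+\qquad\text{for every }t>0 .
\]
Since $\EE W_n^2=1$, the variables $W_n$ are uniformly integrable. So the last expectation tends to $\EE(Z-t)_+\le e^{-t^2/2}$. With $t=2\sqrt{\kappa A}$ we get $c\eta A\le2\sqrt{\kappa A}+1$, which is false for large $A$.
\end{proof}

\section{Proofs of other results}

\subsection{Inscribed polytopes in general convex bodies}\label{sec:class}

Put $\tau(u,h)=h^{-d}V(u/h)$, and let $w\in K$ be a zero of $\ell_u$. As $h\downarrow0$, the sets $h^{-1}(C(u/h)-w)$ increase. Their union is the part of the cone generated by $K-w$ on which $\langle u,\cdot\rangle\ge-1$. Thus $\tau(u,h)$ increases to the volume $\tau_K(u)$ of this convex set. The volume is finite if and only if the set is bounded, that is, if and only if $u$ is interior to the normal cone at $w$.

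\begin{proof}[Proof of Theorem \ref{thm:class}]
Where $h_n(u)>0$, let $\tau_n(u)=\tau(u,h_n(u))$. Then $\tau_n\ge|K|/(\diam K)^d$, and \eqref{eq:Vh} gives $h_n\asymp(n\tau_n)^{-1/(d-1)}$. Hence $h_n\to0$ uniformly, and $\tau_n\uparrow\tau_K$ outside the countable set of facet normals. With $I_n=\int\tau_n^{(d-3)/(d-1)}\,du$ we obtain
\begin{equation}\label{eq:class}
v_n\asymp n^{-\frac{2d}{d-1}}I_n,\qquad\eps_n\asymp\big(\inf_u\tau_n(u)\big)^{-\frac2{d-1}}\,I_n^{-1}.
\end{equation}
For $d=2$ we have $I_n\lesssim1$, for $d=3$ we have $I_n=1$, and for $d\ge4$ we have $I_n\uparrow I(K)$. The variance estimates now follow from Theorem~\ref{thm:main}.

If $K$ has a vertex, then $\inf\tau_n\asymp1$. So the central limit theorem holds exactly when $I_n\to\infty$, that is, when $d\ge4$ and $I(K)=\infty$. If $K$ has no vertex, then $\tau_K\equiv\infty$, and $I(K)=\infty$ for $d\geq4$. Dini's theorem, applied to the continuous functions $1/\tau(\cdot,h)$, gives $\inf\tau_n\to\infty$. For $d\ge3$ it follows from \eqref{eq:class} that $\eps_n\to0$.

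Let $K$ be a polytope and $d\geq4$. Triangulate the tangent cone at a vertex into simplicial cones. On the interior of the normal cone, $\tau_K(u)$ is then a finite sum of terms $c\prod_{i=1}^d|\langle u,e_i\rangle|^{-1}$, where $e_1,\ldots,e_d$ is a basis of $\RR^d$. The power $\frac{d-3}{d-1}<1$ of such a term is homogeneous and locally integrable on $\RR^d$, hence integrable on $S^{d-1}$. The finitely many normal cones cover the sphere, so $I(K)<\infty$.

Finally, let $d=2$ and let $\bd K$ be of class $C^{1,\alpha}$. A cap of small height $h$ contains a boundary arc of length at least $ch^{1/(1+\alpha)}$, so $\sup h_n\lesssim n^{-1-\alpha}$. By \eqref{eq:Vh}, the integral of $V(u/h)^2h^{-3}$ over $h_n(u)/2<h<h_n(u)$ is comparable to $n^{-2}$. Applying \eqref{eq:carleson} to the set of points within distance $s$ of $\bd K$, we get
\[
n^{-2}\int_{S^1}\id\{h_n(u)\le s\}\,du\lesssim s .
\]
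Thus $h_n\gtrsim n^{-2}$ on at least half of the circle. Therefore $v_n\gtrsim n^{-5}$ and $\eps_n\lesssim n^{1-2\alpha}$, which tends to zero if $\alpha>1/2$.
\end{proof}

\subsection{Smooth bodies and projective geometries}\label{sec:proj}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Comparison with the inner and the outer ball gives $V(u/h)\asymp h^{(d+1)/2}$ for $h\le1$, and so $m(u/h)\asymp h^{(d-1)/2}$. Put $w_n=n^{-(d+1)/(d-1)}$. Then $h_n\asymp n^{-2/(d-1)}$, and $\Var F_n\asymp nw_n^2$ by Theorem~\ref{thm:main}.

If $z\in\bd K$ has outer unit normal $\nu$, the inner ball shows that $\ell_u(z)\gtrsim\|u-\nu\|^2$. Hence $\{u:z\in C(u/h)\}$ has measure at most $ch^{(d-1)/2}$. The functions in \eqref{eq:bk} therefore satisfy, uniformly in $z\in\bd K$,
\begin{align*}
b_2(z,z)&\lesssim e^{-cn}+\int_0^1h^{\frac{d+1}2}e^{-cnh^{(d-1)/2}}\,\frac{dh}h\lesssim w_n,\\
\int b_1(z,\cdot)\,d\sigma&\lesssim e^{-cn}+\int_0^1h^{\frac{d-1}2}e^{-cnh^{(d-1)/2}}\,\frac{dh}h\lesssim\frac1n .
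\end{align*}
To estimate $B_1$, condition on the first three entries of all three copies of $X$. The other entries of any one recombination are $n-3$ independent points with law $\sigma$. H\"older's inequality with four equal exponents, Lemma~\ref{lem:diff} and \eqref{eq:bk} bound the conditional expectation by a constant times
\[
b_1(Y_1,Y_2)\,b_1(Y_1',Y_3')\,w_n^4 .
\]
Since $(Y_1,Y_1')$, $Y_2$ and $Y_3'$ are independent, $B_1\lesssim n^{-2}w_n^4$. The same argument gives $B_2\lesssim n^{-1}w_n^4$ and $B_3\lesssim w_n^4$. By Lemma~\ref{lem:stein},
\[
d_{\Kol}(W_n,Z)\lesssim\frac{\sqrt n\,w_n^2}{n\,w_n^2}=n^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:proj}]
Let $K_0\subset\inte K$ be a convex body. It lies in the interior of a polytope with vertices on $\bd K$. If the sample meets a sufficiently small fixed neighbourhood of each of these vertices, then $K_0\subset K_\sigma(n)$. So this inclusion fails with exponentially small probability.

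Changing $\Phi$ on $K_0$, or replacing $K_\sigma(n)$ by $[K_\sigma(n),K_0]$, thus alters $F_n$ by a uniformly bounded variable that is constant outside an event of exponentially small probability. By Lemma~\ref{lem:scale}, $v_n$ and $\eps_n$ are bounded below by a negative power of $n$. Hence the variance and $d_{\Kol}(W_n,Z)$ change by exponentially small amounts, and all our statements persist.

In the projective Riemannian and Finsler geometries of \cite{BRT}, geodesic convex hulls are affine convex hulls, and the volume has a positive continuous Lebesgue density. At almost every $x\in\bd K$, the density of the surface measure is a positive continuous function of $x$ and of the tangent hyperplane at $x$. By compactness, both densities lie between positive constants. Finally, on convex bodies containing a fixed neighbourhood of the origin, the dual volume of order $j\ne0$ is a non-constant affine function of a finite measure with density $\|x\|^{j-d}$ outside that neighbourhood.
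\end{proof}

\subsection{Random points inside a convex body}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
Here $m\asymp V$, so Lemma~\ref{lem:scale} gives $v_n\asymp\int_{\{V\le1/n\}}V^3\,dp$. By \eqref{eq:carleson} with $E=K(1/n)$, we obtain $v_n\lesssim|K(1/n)|/n$. Conversely, each $x\in K(1/n)$ lies in a cap of volume exactly $1/n$. Lemma~\ref{lem:cover} then shows that
\[
1\lesssim\int\id\{x\in C(q/\lambda)\}\,\id\{\lambda^{-d}\le nV(q)\le1\}\,V(q)\,dq .
\]
Integration over $x$ yields $|K(1/n)|\lesssim nv_n$. Hence $v_n\asymp|K(1/n)|/n$ and $\eps_n\asymp(n|K(1/n)|)^{-1}$. B\'ar\'any and Larman \cite{BL} proved that $|K(t)|\gtrsim t(\log\frac1t)^{d-1}$ for every convex body and all small $t$. The assertions now follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{vBE} B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, \emph{Ann. Math. Statist.} 36 (1965), 299--303.

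\bibitem{BL} I. B\'ar\'any and D. G. Larman, Convex bodies, economic cap coverings, random polytopes, \emph{Mathematika} 35 (1988), 274--291.

\bibitem{BRvar} I. B\'ar\'any and M. Reitzner, On the variance of random polytopes, \emph{Adv. Math.} 225 (2010), 1986--2001.

\bibitem{BRpoi} I. B\'ar\'any and M. Reitzner, Poisson polytopes, \emph{Ann. Probab.} 38 (2010), 1507--1531.

\bibitem{BRT} F. Besau, D. Rosen and C. Th\"ale, Random inscribed polytopes in projective geometries, \emph{Math. Ann.} 381 (2021), 1345--1372. Numbering as in arXiv:2005.10502.

\bibitem{BT} F. Besau and C. Th\"ale, Asymptotic normality for random polytopes in non-Euclidean geometries, \emph{Trans. Amer. Math. Soc.} 373 (2020), 8911--8941.

\bibitem{BHI} L. Brandolini, S. Hofmann and A. Iosevich, Sharp rate of average decay of the Fourier transform of a bounded set, \emph{Geom. Funct. Anal.} 13 (2003), 671--680.

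\bibitem{Cha} S. Chatterjee, A new method of normal approximation, \emph{Ann. Probab.} 36 (2008), 1584--1610.

\bibitem{Dur} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, 1970.

\bibitem{HLO} S. Hayakawa, T. Lyons and H. Oberhauser, Estimating the probability that a given vector is in the convex hull of a random sample, \emph{Probab. Theory Related Fields} 185 (2023), 705--746.

\bibitem{HB} C. C. Heyde and B. M. Brown, On the departure from normality of a certain class of martingales, \emph{Ann. Math. Statist.} 41 (1970), 2161--2165.

\bibitem{LP} R. Lachi\`eze-Rey and G. Peccati, New Berry--Esseen bounds for functionals of binomial point processes, \emph{Ann. Appl. Probab.} 27 (2017), 1992--2031.

\bibitem{LSY} R. Lachi\`eze-Rey, M. Schulte and J. E. Yukich, Normal approximation for stabilizing functionals, \emph{Ann. Appl. Probab.} 29 (2019), 931--993.

\bibitem{Par1} J. Pardon, Central limit theorems for random polygons in an arbitrary convex set, \emph{Ann. Probab.} 39 (2011), 881--903.

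\bibitem{Par2} J. Pardon, Central limit theorems for uniform model random polygons, \emph{J. Theoret. Probab.} 25 (2012), 823--833.

\bibitem{Rei03} M. Reitzner, Random polytopes and the Efron--Stein jackknife inequality, \emph{Ann. Probab.} 31 (2003), 2136--2166.

\bibitem{Rei05} M. Reitzner, Central limit theorems for random polytopes, \emph{Probab. Theory Related Fields} 133 (2005), 483--507.

\bibitem{RSW} M. Reitzner, C. Sch\"utt and E. M. Werner, The convex hull of random points on the boundary of a simple polytope, \emph{Discrete Comput. Geom.} 69 (2023), 453--504.

\bibitem{RS} M. Reitzner and M. Sonnleitner, Central limit theorems for random boundary polytopes, arXiv:2509.20058 (2025).

\bibitem{RVW} R. M. Richardson, V. H. Vu and L. Wu, An inscribing model for random polytopes, \emph{Discrete Comput. Geom.} 39 (2008), 469--499.

\bibitem{RdF} J. L. Rubio de Francia, Factorization theory and $A_p$ weights, \emph{Amer. J. Math.} 106 (1984), 533--547.

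\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Tha18} C. Th\"ale, Central limit theorem for the volume of random polytopes with vertices on the boundary, \emph{Discrete Comput. Geom.} 59 (2018), 990--1000.

\bibitem{Tha26} C. Th\"ale, Uniform Berry--Esseen bounds for random polygons, arXiv:2612.00369 (2026).

\bibitem{Tra} T. Trauthwein, Quantitative CLTs on the Poisson space via Skorohod estimates and $p$-Poincar\'e inequalities, arXiv:2212.03782 (2022).

\bibitem{TW} N. Turchi and F. Wespi, Limit theorems for random polytopes with vertices on convex surfaces, \emph{Adv. in Appl. Probab.} 50 (2018), 1227--1245.

\bibitem{Vu} V. H. Vu, Central limit theorems for random polytopes in a smooth convex set, \emph{Adv. Math.} 207 (2006), 221--243.

\end{thebibliography}

\end{document}
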